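# The energy identity for the fractional Ginzburg–Landau equation, up to the boundary and for arbitrary targets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Millot and Sire proved that bounded-energy solutions of the fractional Ginzburg–Landau equation concentrate, inside the domain, on a rectifiable set of codimension one with some positive density. We prove that this density is an integer multiple of $2\pi$, and that the resulting energy identity holds on the closed domain. Away from the concentration set we obtain uniform $C^{1/2}$ estimates across the boundary. More generally, in every dimension and for every nondegenerate potential well $N$, the density is a finite sum of energies of half-harmonic lines in $N$. The proof uses no symmetry of $N$. Its main ingredient is Tartar's quadratic inequality, applied to the vertically integrated stress tensor.

## 1. Introduction

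Let $n\ge1$, let $\Lambda=(-\Delta)^{1/2}$, and let $\omega\subset\mathbb R^n$ be smooth, bounded and open. Let $W\in C^\infty(\mathbb R^m;[0,\infty))$. We assume that $N=\{W=0\}$ is a smooth compact submanifold without boundary, and that $D^2W$ is positive definite on its normal spaces. Let $g:\mathbb R^n\to\mathbb R^m$ be smooth, with $g(\mathbb R^n\setminus\omega)\subset N$. We study
$$
\Lambda v=-\varepsilon^{-1}\nabla W(v)\quad\text{in }\omega,\qquad v=g\quad\text{in }\mathbb R^n\setminus\omega. \tag{1.1}
$$
Weak solutions are the critical points in $g+H^{1/2}_{00}(\omega)$ of
$$
\mathcal E_\varepsilon(v)=\mathcal E(v)+\frac1\varepsilon\int_\omega W(v),\qquad 
\mathcal E(v)=\frac{\gamma_n}4\iint_{\mathbb R^{2n}\setminus(\omega^c)^2}\frac{|v(x)-v(x')|^2}{|x-x'|^{n+1}}\,dx\,dx',
$$
where $\gamma_n=\pi^{-(n+1)/2}\Gamma(\frac{n+1}2)$. We write $v^e$ for the Poisson extension to $\mathbb R^{n+1}_+=\{Z=(x,t):t>0\}$, and $\partial_\nu=-\partial_t$.

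A *bubble* is a nonconstant bounded harmonic function $b:\mathbb R^2_+\to\mathbb R^m$, smooth up to $\mathbb R$, such that
$$
b\in N\ \text{ and }\ \partial_\nu b\perp T_bN\ \text{ on }\mathbb R,\qquad E(b):=\int_{\mathbb R^2_+}|\nabla b|^2<\infty .
$$

### Previous results

The main theorem of Millot and Sire [MS, Theorem 1.1] concerns $W(a)=\frac14(1-|a|^2)^2$. Bounded-energy solutions subconverge weakly to a half-harmonic map, and smoothly in $\omega$ away from a rectifiable set $\Sigma$. The potential energy tends to zero locally in $\omega$. The defect measure in the open set $\omega$ is $\theta\,\mathcal H^{n-1}\llcorner\Sigma$. The function $\theta>0$ is not identified, and no estimate is given at $\partial\omega$. Boundary regularity and general wells are left open there.

Interior small-energy regularity was later extended to a parabolic version of the problem by Hyder, Segatti, Sire and Wang [HSSW], who also treat general targets, and to other fractional orders by Badran and Cozzi [BC]. Das, Hyder and Sire [DHS] study defect measures and bubbling for the parabolic problem. For the interior regularity of fractional harmonic maps see [MPS, KNS, HXZ]. Energy identities for half-harmonic and free boundary harmonic maps in the conformal dimension $n=1$ are due to Da Lio [DL], Laurain and Petrides [LP], and Jost, Liu and Zhu [JLZ].

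For classical harmonic maps and their Ginzburg–Landau approximations in higher dimensions, the energy identity was proved for spheres, using conservation laws, by Lin and Rivière [LR] and Lin and Wang [LW]. General targets were settled by Naber and Valtorta [NV] and Li [Li1]; see also the Hessian estimates [DWW, Li2]. These are interior results for local equations and do not cover (1.1).

### Results

**Theorem 1.** *Let $\varepsilon_k\to0$, and let $v_k$ solve (1.1) with $\varepsilon=\varepsilon_k$ and $\sup_k(\mathcal E_{\varepsilon_k}(v_k)+\|v_k\|_\infty)<\infty$. Along a subsequence, $v_k-v_*\rightharpoonup0$ in $H^{1/2}_{00}(\omega)$, where $v_*$ is weakly half-harmonic into $N$ in $\omega$. There are a compact, countably $(n-1)$-rectifiable set $\Sigma\subset\overline\omega$ with $\mathcal H^{n-1}(\Sigma)<\infty$ and a Borel function $\theta:\Sigma\to(0,\infty)$ with the following properties.*

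**(i)** *The sequence $v_k$ is bounded in $C^{1/2}_{\rm loc}(\mathbb R^n\setminus\Sigma)$. Hence $v_*\in C^{1/2}_{\rm loc}(\mathbb R^n\setminus\Sigma)$, and $v_k\to v_*$ in $C^\alpha_{\rm loc}(\mathbb R^n\setminus\Sigma)$ for $\alpha<1/2$. Moreover $v_*\in C^\infty(\omega\setminus\Sigma)$.*

**(ii)** *We have $\varepsilon_k^{-1}\int_\omega W(v_k)\to0$. As measures on the closed half-space,*
$$|\nabla v_k^e|^2\,dZ\rightharpoonup|\nabla v_*^e|^2\,dZ+\theta\,\mathcal H^{n-1}\llcorner\Sigma ,$$
*and $\mathcal E_{\varepsilon_k}(v_k)\to\mathcal E(v_*)+\frac12\int_\Sigma\theta\,d\mathcal H^{n-1}$.*

**(iii)** *For $\mathcal H^{n-1}$-a.e. $x\in\Sigma$, whether in $\omega$ or on $\partial\omega$, there are finitely many bubbles $b_1,\dots,b_J$ such that*
$$\theta(x)=E(b_1)+\dots+E(b_J).$$
*They are blow-up limits of a subsequence of $v_k^e$ at points tending to $x$.*

**Corollary 2.** *Let $W(a)=\frac14(1-|a|^2)^2$ and $m\ge2$. Under exactly the hypotheses of [MS, Theorem 1.1], Theorem 1 holds with $\theta=2\pi q$, where $q:\Sigma\to\{1,2,\dots\}$. Thus*
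$$\lim_k\mathcal E_{\varepsilon_k}(v_k)=\mathcal E(v_*)+\pi\int_\Sigma q\,d\mathcal H^{n-1},$$
*and the defect measure of [MS] equals $2\pi q\,\mathcal H^{n-1}\llcorner(\Sigma\cap\omega)$.*

To my knowledge, (iii) is new for general $N$ when $n\ge2$, and the statements at $\partial\omega$ are new even for spheres.

If the $v_k$ are minimizers, comparison with $v_*$ and (ii) give $\mathcal H^{n-1}(\Sigma)=0$. The limit is then $C^{1/2}$ near almost every point of $\partial\omega$. This is a partial answer to the boundary regularity question of [MS]. We do not claim boundary regularity for arbitrary weakly half-harmonic maps.

### Method

We use the slicing scheme of [Lin, LR]. The difficulty is to exclude long necks on which the solution resembles $\mathbf a\log|z|$, where $z$ is the two-dimensional variable normal to $\Sigma$. We detect these necks through the discrepancy between vertical and horizontal energy. A logarithmic neck has positive discrepancy, proportional to its energy (Lemma 7.1). Tartar's inequality shows that the discrepancy is nonpositive on average, up to an error that is summable over scales (Lemma 6.1).

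## 2. Stationarity and monotonicity up to the boundary

Write $B_r(x)=\{|Z-(x,0)|<r,\ t\ge0\}$, and let $D_r(x)$ be its flat part. Let $d$ be the signed distance to $\partial\omega$, positive in $\omega$. Constants $c,C$ depend on the data and on the bounds in Theorem 1, but not on $\varepsilon$.

Changing $g$ inside $\omega$, we may assume that $g\in N$ near $\partial\omega$. For a solution $v$, put
$$
u=v^e,\quad w=v-g,\quad U=w^e,\quad f=\Lambda g,\quad P=2W(v)/\varepsilon,\quad \mu=|\nabla U|^2dZ+P\,dx .
$$
The total mass of $\mu$ is bounded, and $|\nabla U|\le C/t$. The function $u-U=g^e$ is smooth up to $\{t=0\}$. For fixed $\varepsilon$, $\Lambda w$ is bounded in $\omega$. Hence $w\in C^{1/2}(\mathbb R^n)$ by [RS, Proposition 1.1], and $w$ is smooth in $\omega$ by bootstrapping.

Rescaling by $Z\mapsto x+rZ$ replaces $\varepsilon$ by $\varepsilon/r$ and multiplies energies by $r^{1-n}$. We keep the same letters for rescaled objects.

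Let $\delta=\operatorname{dist}(\cdot,N)$, let $\pi_N$ be the nearest point projection, and let $\Pi_p$ be the orthogonal projection onto $T_pN$. On some set $\{0<\delta<2\delta_0\}$,
$$
W\simeq\delta^2,\qquad|\nabla W|\simeq\nabla\delta\cdot\nabla W\simeq\delta,\qquad D^2\delta\ge-C,\qquad|\Pi_{\pi_Na}\nabla W(a)|\le C\delta(a)^2. \tag{2.1}
$$
For $p\in N$ and $a$ in a bounded set it follows that
$$
\nabla W(a)\cdot(a-p)\ge-C|\nabla W(a)|\,|a-p|^2. \tag{2.2}
$$
Indeed, this is trivial unless $|a-p|$ is small. In that case write $a-p=(a-\pi_Na)+(\pi_Na-p)$, and note that the second vector is tangent at $\pi_Na$ up to $O(|a-p|^2)$.

**Lemma 2.1.** *For $r\le1$, $\ \varepsilon^{-1}\int_{D_r(x)}|\nabla W(v)|\le C\big(\mu(B_{2r}(x))+r^{n-1}\big)$.*

*Proof.* Take a smooth $\gamma:[0,\infty)\to[0,1]$ that vanishes near $0$ and on $[2\delta_0,\infty)$, equals $1$ on $[\sigma,\delta_0]$, and satisfies $\gamma'\ge-C$. Then $\Psi=\gamma(\delta)\nabla\delta$ satisfies $D\Psi\ge-C$, uniformly in $\sigma$.

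Let $\zeta$ be a cutoff for $B_r(x)$ in $B_{2r}(x)$. The trace of $\zeta\Psi(u)$ vanishes outside $\omega$, so it is an admissible test function. This gives
$$
\varepsilon^{-1}\int\zeta\,\nabla W(v)\cdot\Psi(v)\le C\int_{B_{2r}(x)}\big(|\nabla u|^2+r^{-1}|\nabla u|\big).
$$
Let $\sigma\to0$ and use (2.1). Where $\delta(v)\ge\delta_0$, use $|\nabla W(v)|\le CW(v)$. ∎

Let $\mathbf Y$ be a smooth vector field on the closed half-space, bounded together with its derivatives. Assume that $\mathbf Y=(Y,0)$ on $\{t=0\}$, with $Y$ compactly supported. Put
$$
\mathcal V(\mathbf Y)=\int\Big(|\nabla U|^2\operatorname{div}\mathbf Y-2\sum_{i,j}\partial_iU\cdot\partial_jU\,\partial_i\mathbf Y_j\Big)dZ+\int P\operatorname{div}Y\,dx,
$$
and set $\beta_i=2w\cdot\partial_if+2\varepsilon^{-1}\nabla W(v)\cdot\partial_ig$.

**Lemma 2.2.** *If $Y\cdot\nabla d\ge0$ on $\partial\omega$, then*
$$
\mathcal V(\mathbf Y)+\int\big(2f\cdot w\operatorname{div}Y+\beta\cdot Y\big)\,dx\ge0. \tag{2.3}
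$$

*Proof.* The function $w$ is critical in $H^{1/2}_{00}(\omega)$ for
$$\mathcal J(w)=\int|\nabla w^e|^2+2\int f\cdot w+\frac2\varepsilon\int W(g+w).$$
Let $\Phi_\tau$ be the flow of $\mathbf Y$. For $\tau\ge0$ it maps $\omega$ into itself, so $w_\tau=w\circ\Phi_\tau^{-1}$ is admissible. Criticality and the convexity of the quadratic term give
$$\mathcal J(w_\tau)-\mathcal J(w)\ge-C_\varepsilon\|w_\tau-w\|_{L^2}^2.$$
Interpolation between $L^2$ and $H^1$ gives $\|w_\tau-w\|^2_{L^2}\le C\tau\|w\|^2_{H^{1/2}}$. By density of smooth functions, this quantity is in fact $o(\tau)$.

Finally, $\int|\nabla w_\tau^e|^2\le\int|\nabla(U\circ\Phi_\tau^{-1})|^2$. Change variables in all three terms and differentiate at $\tau=0^+$. ∎

If $Y$ is tangent to $\partial\omega$, equality holds in (2.3). If in addition $\mathbf Y$ is supported in $B_r(x)$ with $r\le1$, Lemma 2.1 gives
$$
|\mathcal V(\mathbf Y)|\le Cr\,\|\nabla\mathbf Y\|_\infty\big(\mu(B_{2r}(x))+r^{n-1}\big). \tag{2.4}
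$$

Let $\psi$ be smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Define
$$\Theta(x,r)=r^{1-n}\int\psi(|Z-x|/r)\,d\mu .$$
For a small constant $r_0$, set $r_x=r_0$ if $x\in\partial\omega$, and $r_x=\min(r_0,|d(x)|)$ otherwise.

**Lemma 2.3.** *For every $x\in\mathbb R^n$,*
$$
\mu(B_r(x))\le Cr^{n-1}\qquad(r>0), \tag{2.5}
$$
$$
\partial_r\Theta(x,r)\ge r^{-n}\int_{D_{r/2}(x)}P-C\qquad(0<r<r_x). \tag{2.6}
$$
*If $r\le r_0$ and $\mu(B_r(x))\le\eta r^{n-1}$, then*
$$
\mu(B_{r'}(x'))\le C(\eta+r)\,r'^{\,n-1}\qquad(x'\in D_{r/8}(x),\ r'\le r/8). \tag{2.7}
$$

*Proof.* Translate so that the centre is $0$. If $0\notin\partial\omega$, use $\mathbf Y=\psi(|Z|/r)Z$ in (2.4). If $0\in\partial\omega$, use
$$\mathbf Y=\psi(|Z|/r)\,\big(x+(d-x\cdot\nabla d)\nabla d,\ t\big).$$
This field is tangent to $\partial\omega$, and its gradient differs from that of the first field by $O(r)$. In both cases the usual computation gives, for $r<r_x$,
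$$
\partial_r\Theta(x,r)\ge r^{-n}\int_{D_{r/2}(x)}P-C\big(1+\Theta(x,4r)\big).
$$
For $x\in\partial\omega$, integration shows that $M=\sup_{[r,r_0]}\Theta(x,\cdot)$ satisfies $M\le C(r_0)+Cr_0M$. For small $r_0$ this proves (2.5) at boundary points. At other points, radii $r\ge|d(x)|$ are controlled by balls centred on $\partial\omega$, and the same absorption handles smaller radii.

Now (2.6) follows. To obtain (2.7), integrate (2.6) first about $x'$ and then, if necessary, about its nearest boundary point. ∎

Combining (2.5) with $|\nabla U|\le C/t$, we also get
$$
\int_{D_r(x)}\int_0^\infty|\nabla U|^2\le Cr^{n-1}\qquad(r>0). \tag{2.8}
$$

## 3. Small-energy regularity

We use the following linear estimate. If $u$ is harmonic in $B_{1/2}$, then
$$
|\nabla u|\le C\big(\operatorname{osc}u+\|\partial_\nu u\|_{L^\infty(D_{1/2})}\big)(1+|\log t|)\quad\text{in }B_{1/4}. \tag{3.1}
$$
It follows by subtracting a single layer potential and reflecting. We also use the harmonic polynomial
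$$Q_{x_1}=|x-x_1|^2-nt^2+(n+1)t,$$
which satisfies $Q_{x_1}\ge|Z-x_1|^2$ for $0\le t\le1$.

**Lemma 3.1.** *There is $\eta>0$ with the following property. Consider a rescaled solution, with any $\varepsilon>0$, such that $\overline{D_2}\subset\omega$ and $t|\nabla u|\le\eta$ in $B_2$. Then*
$$
\sup_{B_1}t^{1/4}|\nabla u|+\sup_{D_1}\varepsilon^{-1}|\nabla W(v)|\le C\inf_{a\in\mathbb R^m}\|u-a\|_{L^1(B_2)}\le C\|\nabla u\|_{L^1(B_2)} .
$$

*Proof. Step 1.* We show that if $L=\sup_{B_1}t^{1/4}|\nabla u|$ is small, then $|\partial_\nu u|\le CL$ on $D_{1/2}$.

We have $\operatorname{osc}_{B_1}u\le CL$. Testing the equation with a cutoff shows that an average of $\nabla W(v)$ is $O(\varepsilon L)$. Hence $|\nabla W(u)|\le C(1+\varepsilon)L$ in $B_1$. This suffices unless $\varepsilon$ is small.

If $\varepsilon$ is small, (2.5) and the small oscillation give $\delta(u)<\delta_0$. By (2.1), $\varphi=\delta(u)$ satisfies $\varphi\le CL$ and, where it is positive,
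$$
-\Delta\varphi\le CLt^{-1/2},\qquad\partial_\nu\varphi\le-c\varphi/\varepsilon .
$$
For $x_1\in D_{1/2}$, compare $\varphi$ on $B_{1/2}(x_1)$ with
$$C_1L\,(Q_{x_1}+t-t^{3/2})+C_2L\varepsilon.$$
For large $C_1$, the difference has no positive maximum in the interior or on the spherical boundary. If $cC_2>(n+2)C_1$, it has none on the flat boundary. Thus $\varphi(x_1)\le C_2L\varepsilon$, which proves the claim.

*Step 2.* We use point selection, as in [CS]. Let $Z_0=(x_0,t_0)$ maximize $(2-|Z|)^{n+2}t^{1/4}|\nabla u|$. We may assume that the maximum is positive. Put $\ell=2-|Z_0|$.

Suppose that $t_0<\ell/(4M)$, where $M$ is a large constant, and let $\tilde u(Z)=u(x_0+Mt_0Z)$. By maximality, the quantity $L$ associated with $\tilde u$ satisfies
$$L\le CM^{-1/4}|\nabla\tilde u(0,1/M)|\le CM^{3/4}\eta.$$
If $\eta$ is small in terms of $M$, Step 1 and (3.1) give
$$|\nabla\tilde u(0,1/M)|\le CM^{-1/4}\log M\;|\nabla\tilde u(0,1/M)|.$$
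This is impossible for large $M$.

Hence $t_0\ge c\ell$, and interior estimates for harmonic functions bound the maximum by $C\|u-a\|_{L^1(B_2)}$. This gives the gradient estimate on $B_{3/2}$. Since $u$ is bounded, Step 1 now applies on balls of a fixed small radius and gives the other estimate. ∎

Let $\rho=(d^2+t^2)^{1/2}$ be the distance to $\partial\omega\times\{0\}$.

**Proposition 3.2.** *There are $\eta_0,r_0>0$ with the following property. Let $x\in\mathbb R^n$ and $r\le r_0$. If either $\mu(B_r(x))\le\eta_0r^{n-1}$ or $r\le\varepsilon$, then*
$$
|\nabla U|^2\le\frac{C}{r\sqrt{t\min(\rho,r)}}\ \text{ in }B_{cr}(x),\qquad
\frac{|\nabla W(v)|}\varepsilon\le\frac C{\sqrt{r\min(|d|,r)}}\ \text{ in }D_{cr}(x). \tag{3.2}
$$
*In particular $|\nabla U|^2\le C/(rt)$ there, so $[U]_{C^{1/2}(B_{cr}(x))}\le Cr^{-1/2}$.*

*Proof.* Consider first the small-energy case, and put $\eta'=(\eta_0+r_0)^{1/2}$. Near $\omega$, (2.7) gives $t|\nabla u|\le C\eta'\le\eta$ in $B_{r/16}(x)$. If $|d(x)|\ge cr$, we use Lemma 3.1 when $x\in\omega$, and odd reflection of $U$ otherwise.

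It remains to work about a boundary point. Rescale by a fixed fraction of $r$, so that $0\in\partial\omega$ and the smallness estimates hold throughout $B_2$. Since $g\in N$ near $\partial\omega$, (2.2) gives
$$
\partial_\nu|U|\le C\varepsilon^{-1}|\nabla W(v)|\,|U|+C\quad\text{on }\omega\cap D_1\cap\{U\neq0\}. \tag{3.3}
$$
Lemma 3.1 at scale $d$ gives $\varepsilon^{-1}|\nabla W(v)|\le C\eta'/d$.

Write $d+it=\rho e^{i\vartheta}$ with $0\le\vartheta\le\pi$. On functions of $(d,t)$ the Laplacian is $\partial_d^2+\partial_t^2+(\Delta d)\partial_d$.

*First barrier.* Let
$$\mathcal B_1=\rho^{1/3}\cos\Big(\frac{2\vartheta}5+\frac\pi{20}\Big)(1-|Z|^2)^{-1/3}.$$
The cosine is bounded below on $[0,\pi]$, and $2/5>1/3$. Hence $-\Delta\mathcal B_1>0$ where $\rho\le c(1-|Z|^2)$. Elsewhere $\mathcal B_1\ge c$. On $\omega$ we have $\partial_\nu\mathcal B_1=\frac25\tan(\frac\pi{20})\,\mathcal B_1/d$.

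Since $U\in C^{1/2}$ for fixed $\varepsilon$, the quotient $|U|/\mathcal B_1$ tends to zero at $\{\rho=0\}$ and at $\{|Z|=1\}$. Suppose it has a positive maximum in the region $\rho<c(1-|Z|^2)$. As $|U|$ is subharmonic and vanishes on $\omega^c$, the maximum point lies on $\omega$. There (3.3) gives
$$c|U|/d\le C\eta'|U|/d+C.$$
For small $\eta'$ this yields $|U|\le Cd$ at that point. In all cases the maximum is at most $C$. Thus $|U|\le C\rho^{1/3}$ in $B_{3/4}$.

Lemma 3.1 now gives $\varepsilon^{-1}|\nabla W(v)|\le Cd^{-2/3}$. By (3.3),
$$
\partial_\nu|U|\le Cd^{-1/3}\quad\text{on }\omega\cap D_{1/2}\cap\{U\ne0\}. \tag{3.4}
$$

*Second barrier.* For $x_1\in\partial\omega\cap D_{1/4}$, let
$$\mathcal B_2=\rho^{1/2}\cos\frac\vartheta2-\rho^{2/3}\sin\frac{3(\pi-\vartheta)}5+Q_{x_1}.$$
Note that $\frac12<\frac35<\frac23$. On a ball of fixed small radius about $x_1$ we have $\mathcal B_2\ge|Z-x_1|^2$, and
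$$
-\Delta\mathcal B_2\ge(c\rho^{-4/3}-C\rho^{-1/2})(\pi-\vartheta)>0,\qquad\partial_\nu\mathcal B_2\ge cd^{-1/3}\ \text{ on }\omega.
$$
By (3.4) and the maximum principle, $|U|\le C\mathcal B_2$. Taking $x_1$ to be the nearest boundary point gives $|U|\le C\rho^{1/2}$ near $0$.

Now (3.2) follows from estimates at scale $\rho$. Use interior estimates for harmonic functions where $t\ge c|d|$, Lemma 3.1 above $\omega$, and odd reflection above $\omega^c$.

If instead $r\le\varepsilon$, then after rescaling $|\partial_\nu U|\le C$ on $\omega$. So (3.4) holds at once, and the same proof applies with (3.1) in place of Lemma 3.1. ∎

## 4. Proof of Theorem 1(i) and (ii)

This section follows the argument of [MS], now on the closed domain. Pass to a subsequence such that $w_k\rightharpoonup w_*$ in $H^{1/2}$ and $\mu_k\rightharpoonup\mu_*$. Then $v_*=g+w_*$ takes values in $N$. No energy escapes to infinity, since $|\nabla U_k|\le C|Z|^{-n-1}$ for large $|Z|$.

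By (2.6), the $\psi$-weighted density of $\mu_*$ exists at each point, for every $\psi$. Letting $\psi$ approach $1_{[0,1)}$ shows that $\lim_{r\to0}r^{1-n}\mu_*(B_r(x))$ exists. Let $\Sigma$ be the set where this limit is at least $\eta_0$.

Near any $x\notin\Sigma$, (3.2) holds uniformly for large $k$. There $v_k\to v_*$ uniformly, $\nabla U_k\to\nabla U_*$ in $L^2$ by dominated convergence, and
$$
P_k\le C\delta(v_k)\,\varepsilon_k^{-1}|\nabla W(v_k)|\to0\quad\text{in }L^1. \tag{4.1}
$$
By (3.2), the density of $\mu_*$ vanishes near $x$. Thus $\Sigma$ is compact. It lies in $\overline\omega$ by odd reflection, and $\mu_*=|\nabla U_*|^2dZ+\mu_*\llcorner\Sigma$.

The density bounds show that $\mu_*\llcorner\Sigma$ is comparable to $\mathcal H^{n-1}\llcorner\Sigma$. The measure $|\nabla U_*|^2dZ$ has zero $(n-1)$-density $\mathcal H^{n-1}$-a.e. Hence $\mu_*\llcorner\Sigma$ has positive finite density almost everywhere. By Preiss's theorem [Pr], it is a rectifiable measure $\theta\,\mathcal H^{n-1}\llcorner\Sigma$.

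Any weak limit $P_*$ of $P_k\,dx$ is concentrated on $\Sigma$. By (2.6),
$$\int_0^{r_x}r^{-n}P_*(D_{r/2}(x))\,dr<\infty\quad\text{for every }x.$$
So $P_*$ has zero $(n-1)$-density everywhere. Since $\mathcal H^{n-1}(\Sigma)<\infty$, we get $P_*=0$. Together with
$$2\mathcal E_{\varepsilon_k}(v_k)=2\mathcal E(g)+2\int f\cdot w_k+\int d\mu_k,$$
this proves (ii).

Locally in $\omega\setminus\Sigma$, $\Lambda v_k$ is bounded, and its tangential part tends to zero by (2.1). Thus $\Lambda v_*\perp T_{v_*}N$ there. A compact set of finite $\mathcal H^{n-1}$ measure has zero $H^1$-capacity in $\mathbb R^{n+1}$. Multiplying bounded tangential test functions by capacity cutoffs therefore extends the equation to $\omega$.

Finally, bounded weakly half-harmonic maps are smooth on open sets where they are continuous, and everywhere in their domain when $n=1$ ([Sch]; [MS, Theorem 1.2 and Remark 4.24]). This completes the proof of (i). ∎

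## 5. Blow-up and slicing

Fix $x_*\in\Sigma$ at which the blow-ups of $\mu_*$ converge to $\theta\,\mathcal H^{n-1}\llcorner L$, where $\theta=\theta(x_*)$ and $L$ is an $(n-1)$-plane. If $x_*\in\partial\omega$, we also require $L=T_{x_*}\partial\omega$. Almost every point of $\Sigma$ has these properties.

Use coordinates $x=(y,s)\in\mathbb R^{n-1}\times\mathbb R$ and $z=s+it$, with $L=\{z=0\}$. When $n=1$ the variable $y$ is absent.

Rescale about $x_*$ by factors $\lambda_k\ge\varepsilon_k$ that tend to zero sufficiently slowly. **From now on all objects refer to this rescaled sequence.** Then $\varepsilon_k\le1$ and
$$
\mu_k\rightharpoonup\theta\,\mathcal H^{n-1}\llcorner L. \tag{5.1}
$$
If $x_*\in\partial\omega$, then $d_k\to s$ locally smoothly, and we put $\tilde d_k=d_k$. Otherwise $d_k\to\infty$, and we put $\tilde d_k=s$. The fields
$$\tau_{k,i}=e_i-(\partial_i\tilde d_k)\nabla\tilde d_k\qquad(i<n)$$
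are tangent to $\partial\omega_k$ on any fixed ball for large $k$, and converge smoothly to $e_i$.

We use Allard's strong constancy lemma ([Al]; see also [DDG]) in the following form. Let $E_k\ge0$ be bounded in $L^1$ of a ball and converge to a constant in distributions. If $|\int E_k\nabla\varphi|\le o(1)\|\varphi\|_{C^1}$ uniformly over test functions $\varphi$, then $E_k$ converges in $L^1_{\rm loc}$.

**Lemma 5.1.** *We have $\nabla_yU_k\to0$ in $L^2_{\rm loc}$ of the closed half-space. There are $\sigma_k\to0$ and sets $\mathcal G_k\subset\{|y|<2\}$, whose complements in this ball have measure tending to zero, such that for $y\in\mathcal G_k$*
$$
\Big|\int_{|z|<1/2}|\nabla U_k|^2(y,z)\,dz-\theta\Big|\le\sigma_k, \tag{5.2}
$$
$$
\sup_{0<r<1}r^{1-n}\int_{|y'-y|<r}\int_{|z|<4}|\nabla_yU_k|^2\le\sigma_k. \tag{5.3}
$$
*Moreover, $\int_{D_2\cap\{y\notin\mathcal G_k\}}\int_0^\infty|\nabla U_k|^2\to0$.*

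*Proof.* On fixed balls, the right side of (2.4) is now $O(\lambda_k)\|\nabla\mathbf Y\|_\infty$. Take $\mathbf Y=\zeta\,(\tilde d_k\nabla\tilde d_k,t)$, where $\zeta\ge0$ is a cutoff. The terms containing $\nabla\zeta$ tend to zero by (5.1). Hence
$$2\int\zeta|\nabla_yU_k|^2+\int\zeta P_k\to0.$$

Next take $\mathbf Y=\varphi(y)\zeta(z)\tau_{k,i}$, with $\zeta=1$ on $\{|z|\le1\}$. This shows that $E_k(y)=\int\zeta(z)|\nabla U_k|^2dz$ satisfies the hypothesis of Allard's lemma. Thus $E_k\to\theta$ in $L^1_{\rm loc}$. By (5.1), the same holds for the integral in (5.2).

Chebyshev's inequality gives (5.2), and the weak $(1,1)$ maximal inequality gives (5.3). The last assertion follows from the $L^1$ convergence, (5.1), and $|\nabla U_k|\le C/t$. ∎

Fix $y_k\in\mathcal G_k$. A *frame* is a sequence $(s_k,r_k)$ with $|s_k|\le3$ and $0<r_k\le1$. To work in a frame means to rescale about $(y_k,s_k)$ by $r_k$.

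**Lemma 5.2.** *In any frame, a subsequence of $u_k$ converges locally smoothly in $\{t>0\}$ to a function $b(z)$ that is either constant or a bubble, and $|b_s|=|b_t|$. If $b$ is a bubble, then $s_k,r_k\to0$ and $E(b)\ge c$.*

*Suppose that $r_k\to0$ and that, in the frame, (3.2) holds at a fixed scale about each point of $\{y=0,\ t=0\}$ for large $k$. Then $\mu_k\rightharpoonup|\nabla b|^2dZ$ in the frame.*

*Proof.* If $r_k$ or $s_k$ stays away from zero, the limit is constant by (5.1) and Proposition 3.2. Assume now that $r_k\to0$ and $\varepsilon_k/r_k\to\varepsilon_\infty\in[0,\infty]$. If $\varepsilon_\infty=\infty$, Proposition 3.2 at scale $\varepsilon_k$ shows that the limit measure is zero. So let $\varepsilon_\infty<\infty$.

By (5.3), $\nabla_yU_k\to0$ in $L^2_{\rm loc}$ in the frame. Testing (2.4) with $\varphi\tau_{k,i}$ shows that the limit measure has the form $dy\otimes\mu'$. By (2.5), $\mu'$ is finite. Thus $b=b(z)$ has finite energy, and Proposition 3.2 applies near all but finitely many points of the real line.

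The domains converge to $\mathbb R^{n-1}\times\mathcal I$, where $\mathcal I$ is $\mathbb R$, a half-line, or empty. On $\mathbb R\setminus\mathcal I$, $b$ equals the constant $g(x_*)\in N$. We pass to the limit as in Section 4 and remove the exceptional points by capacity. It follows that $b$ is smooth up to $\mathcal I$. On $\mathcal I$ it satisfies

- $b\in N$ and $\partial_\nu b\perp T_bN$, if $\varepsilon_\infty=0$;
- $\partial_\nu b=-\nabla W(b)/\varepsilon_\infty$, with $\int_{\mathcal I}W(b)<\infty$, if $\varepsilon_\infty>0$.

In the second case, apply the Pohozaev identity with the dilation about the endpoint of $\mathcal I$ (or about $0$), cut off at radii $1/R$ and $R$. The errors tend to zero as $R\to\infty$, because the energy is finite. We obtain $\int_{\mathcal I}W(b)=0$. Thus $b\in N$ and $\partial_\nu b=0$ on $\mathcal I$.

In both cases the Hopf differential $\partial_zb\cdot\partial_zb$ is real on $\mathbb R\setminus\partial\mathcal I$. It extends by reflection to an integrable holomorphic function on $\mathbb C$ minus at most one point, so it vanishes. Hence $|b_s|=|b_t|$.

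If $\varepsilon_\infty>0$ or $\mathcal I\ne\mathbb R$, then $\nabla b$ vanishes on a boundary interval, and $b$ is constant. Otherwise $b$ is constant or a bubble.

For a bubble, $\Lambda b$ is normal to $N$, and the component of $b(s)-b(s')$ normal at $b(s)$ is $O(|b(s)-b(s')|^2)$. Therefore
$$\operatorname{osc}b\le\int_{\mathbb R}|b_s|=\int_{\mathbb R}|\Lambda b|\le CE(b).$$
It follows that $E(b)=\int_{\mathbb R}(b-b(0))\cdot\Lambda b\le CE(b)^2$, so $E(b)\ge c$.

The final assertion follows from dominated convergence, (4.1), and the invariance of the limit measure in $y$. ∎

Call two frames *separated* if the hyperbolic distance between their points $s_k+ir_k$ tends to infinity. Hyperbolic discs of any fixed radius about separated frames are eventually disjoint. By (5.2), the bubbles of pairwise separated frames therefore have total energy at most $\theta$.

After finitely many extractions we obtain a *maximal family* $(s_k^j,r_k^j)$, $1\le j\le J$, of pairwise separated frames with bubbles $b_j$. Maximal means that, along any subsequence, a frame separated from all of these has only constant limits. Set
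$$
R_k^j(z)=|z-s_k^j|+r_k^j,\qquad R_k=\min(1,R_k^1,\dots,R_k^J).
$$

**Lemma 5.3.** *There is $c>0$, depending on the sequence, such that for large $k$*
$$\mu_k(B_r(y_k,s))\le\eta_0r^{n-1}\qquad\text{whenever }|s|\le3\text{ and }r\le cR_k(s).$$

*Proof.* Let $\varrho_k(s)\le1$ be the largest radius up to which this inequality holds. Proposition 3.2 at scale $\varepsilon_k$ gives $\varrho_k\ge c\varepsilon_k$. By (5.1) and (2.7), $\varrho_k(s)\ge c$ for $1\le|s|\le3$.

Suppose that $\inf\varrho_k/R_k\to0$ along a subsequence. Choose $s_k$ attaining the infimum up to a factor $2$, and put $r_k=\varrho_k(s_k)$. Then $|s_k|<1$ and $r_k=o(R_k(s_k))$. Since $R_k$ is $1$-Lipschitz, for every fixed $\sigma\in\mathbb R$ we have $\varrho_k(s_k+\sigma r_k)\ge r_k/3$ for large $k$.

The last part of Lemma 5.2 therefore applies to the frame $(s_k,r_k)$. In this frame $\mu_k(B_1)=\eta_0$, so the limit is a bubble. The frame is separated from the maximal family, a contradiction. ∎

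Combining this with Proposition 3.2 and $|\nabla U_k|\le C/t$, we get for $|z|<1/2$
$$
|\nabla U_k|^2(y_k,z)\le\frac{C}{R_k(z)\sqrt{t\,|d_k(y_k,s)|}}+\frac{C}{R_k(z)^{3/2}\sqrt t}+\frac C{R_k(z)^2}. \tag{5.4}
$$
The slice is uniformly transversal to $\partial\omega_k$. Hence, in any frame, the slice energy density is equi-integrable on bounded sets where $R_k/r_k$ is bounded below. In particular $J\ge1$, since otherwise the integral in (5.2) would tend to zero.

## 6. The discrepancy inequality

We often omit the index $k$. On $\mathbb R^n$ define
$$
S_{ij}=\int_0^\infty\partial_iU\cdot\partial_jU\,dt\quad(i,j\le n),\qquad
\mathfrak m=\operatorname{tr}S,\qquad h=\int_0^\infty\big(|\partial_tU|^2-|\nabla_xU|^2\big)\,dt .
$$
Fix an even mollifier $\phi\ge0$, supported in $D_{1/2}$, with $\phi(0)>0$. Put $K=\phi*\phi$ and $\kappa=\int K(y,0)\,dy>0$. With $\phi_r=r^{-n}\phi(\cdot/r)$ and $K_r=\phi_r*\phi_r$, set
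$$
H(x,r)=r\,(K_r*h)(x).
$$
Fix $\chi\in C_c^\infty(D_2;[0,1])$ with $\chi=1$ on $D_{3/2}$.

**Lemma 6.1.** *For $0<r\le1$ and large $k$,*
$$
\int\chi^2H_k(x,r)\,\mathfrak m_k(x)\,dx\le Cr^{1/2}.
$$

*Proof.* Let $\tilde h=h+P+2f\cdot w$ and
$$T=\tilde h\,I+2(\mathfrak mI-S).$$
By (2.5) and (2.8), $\int_{D_r(x)}|T|\le Cr^{n-1}$ for $r\le4$.

For $\mathbf Y(x,t)=(Y(x),0)$, the left side of (2.3) is
$$\mathcal L(Y)=\int(T:\nabla Y+\beta\cdot Y).$$
Let $Y$ be supported in $D_3$, and let $\zeta$ be a cutoff for $D_3$ in $D_4$. Applying (2.3) to the fields $\|Y\|_\infty\zeta\nabla\tilde d_k\pm Y$, and using Lemma 2.1, gives $|\mathcal L(Y)|\le C\|Y\|_\infty$. Thus $\operatorname{div}T$ is a measure of uniformly bounded mass in $D_3$.

If $n=1$, then $T=\tilde h$ is bounded in $BV(D_3)$. So $h\le C$ and $H\le Cr$, which suffices.

Let $n\ge2$ and $T'=\chi T$. For a complex symmetric matrix $X$ and a real unit vector $e$, Cauchy–Schwarz for the trace on $e^\perp$ gives
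$$
|\operatorname{tr}X|^2-(n-1)|X|^2\le C|X|\,|Xe| .
$$
When $Xe=0$ this is Tartar's inequality [Ta]; see also [CMO]. Apply it to $X=\widehat{T'}(\xi)$ and $e=\xi/|\xi|$. For $T_r=\phi_r*T'$, Plancherel's theorem gives
$$
\int\big[(\operatorname{tr}T_r)^2-(n-1)|T_r|^2\big]\le C\int|\hat\phi(r\xi)|^2\,\frac{|\widehat{T'}|\;|\widehat{\operatorname{div}T'}|}{|\xi|}\,d\xi . \tag{6.1}
$$
The functions $T_r$ and $\operatorname{div}T_r$ are bounded in $L^1$. Their supremum norms are at most $C/r$ and $C/r^2$, respectively. Taking $r\simeq1/R$, we obtain for $R\ge1$
$$
\int_{|\xi|\le R}|\widehat{T'}|^2\le CR,\qquad\int_{|\xi|\le R}|\widehat{\operatorname{div}T'}|^2\le CR^2 .
$$
The dyadic shell $|\xi|\simeq R$ thus contributes at most $CR^{1/2}(1+rR)^{-2}$ to (6.1). The region $|\xi|\le1$ contributes at most $C$, since $|\widehat{\operatorname{div}T'}|\le C|\xi||\widehat{T'}|$. Hence the right side of (6.1) is at most $Cr^{-1/2}$.

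Let $\tilde h_r,\mathfrak m_r,S_r$ be the convolutions of $\chi\tilde h,\chi\mathfrak m,\chi S$ with $\phi_r$. Direct expansion gives
$$
(\operatorname{tr}T_r)^2-(n-1)|T_r|^2=n\tilde h_r^2+4(n-1)\,\tilde h_r\mathfrak m_r+4(n-1)\big(\mathfrak m_r^2-|S_r|^2\big).
$$
The last term is nonnegative, because $S_r$ is positive semidefinite with trace $\mathfrak m_r$. Therefore
$$
\iint K_r(x-x')\,\chi(x')\tilde h(x')\,\chi(x)\mathfrak m(x)\,dx'dx=\int\tilde h_r\mathfrak m_r\le Cr^{-1/2}.
$$
Discard $P\ge0$. The term $f\cdot w$ contributes $O(1)$. By (2.8), replacing $\chi(x')$ by $\chi(x)$ also costs $O(1)$. Multiplying by $r$ proves the lemma. ∎

To sum over scales we need an integrable majorant for $H$. For harmonic $V$ put
$$
\|V\|^2=\int t^{1/2}(1+|Z|)^{-n}|\nabla V|^2dZ,\qquad I_V(t)=\int K(x)\big(|V_t|^2-|\nabla_xV|^2\big)(x,t)\,dx .
$$
Then
$$
|I_V(t)|\le C\|V\|^2\min(t^{-1/2},t^{-3/2}). \tag{6.2}
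$$
For $t\ge1$ this follows from the mean value inequality. For $t<1$, integrate from $t$ to $1$ the identity $I_V'=2\sum_i\int\partial_iK\;V_t\cdot\partial_iV\,dx$, which follows from harmonicity.

With $V=U(x+r\,\cdot)$, define $e(x,r)=\|V\|^2$. Define $e'(x,r)$ in the same way, with $\nabla_yV$ in place of $\nabla V$. Since $H(x,r)=\int_0^\infty I_V\,dt$, (6.2) and (2.5) give
$$|H|\le Ce\le C.$$
The weight in $\|V\|$ vanishes at $t=0$, and by (2.5) the region $|Z|>R$ contributes $O(R^{-1/2})$. So $e\to0$ along any sequence of rescalings with constant limit. In particular, by (5.1),
$$
H_k\to0\quad\text{uniformly on }D_2\times[r,1],\text{ for each }r>0. \tag{6.3}
$$
Moreover, (6.2), dominated convergence and the identity $|b_s|=|b_t|$ of Lemma 5.2 give
$$
H_k((y_k,s_k),r_k)\to0\quad\text{for every frame, whenever }y_k\in\mathcal G_k. \tag{6.4}
$$

Set
$$
F(x)=\int_0^1H(x,r)\frac{dr}r,\qquad G(x)=\int_0^1e(x,r)\frac{dr}r,\qquad G'(x)=\int_0^1e'(x,r)\frac{dr}r .
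$$
Then $|F|\le CG$. Using Lemma 6.1 for small $r$ and (6.3) for the remaining $r$, we obtain
$$
\limsup_k\int\chi^2F_k\,\mathfrak m_k\,dx\le0. \tag{6.5}
$$

**Lemma 6.2.** *We have $\int_{D_2}G_k^2\,\mathfrak m_k\,dx\le C$ and $\int_{D_2}G_k'\,\mathfrak m_k\,dx\to0$.*

*Proof.* Let $\Gamma(x,Z)=t^{1/2}|Z-x|^{1/2-n}$. For $x\in D_2$ and $R\ge4$, integration in $r$ and (2.5) give
$$
G(x)\le C\int_{B_R}\Gamma(x,Z)|\nabla U|^2dZ+CR^{-1/2}.
$$
The same holds for $G'$ with $\nabla_yU$. By (2.8) and dyadic summation,
$$\int_{D_2}\Gamma(x,Z)\,\mathfrak m(x)\,dx\le C\quad\text{for every }Z.$$
The second assertion follows from Lemma 5.1 by letting $k\to\infty$ and then $R\to\infty$.

For the first, let $Z,Z'$ have heights $t\le t'$, and put $\ell=|Z-Z'|+t'$. Every $x\in\mathbb R^n$ is at distance at least $\ell/3$ from one of the two points. Hence
$$
\int_{D_2}\Gamma(x,Z)\Gamma(x,Z')\,\mathfrak m(x)\,dx\le Ct'^{1/2}\ell^{1/2-n}.
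$$
By (2.5), the integral of the right side against $d\mu(Z)$ is bounded, uniformly in $Z'$. Take $R=4$ and integrate in $Z'$. ∎

## 7. Necks

For $x=(y,s)$ put
$$
A(x,r)=r^2\int_0^\pi|\nabla U|^2(y,s+re^{i\vartheta})\,d\vartheta .
$$
Thus $\int A\,dr/r$ is the slice energy, written in polar coordinates about $x$.

Fix $y_k\in\mathcal G_k$, a maximal family, and points $x_k=(y_k,s_k)$ with $|s_k|\le2$. The *critical scales* of $x_k$ are
$$
1,\qquad\varepsilon_k,\qquad\min(1,\varepsilon_k+|d_k(x_k)|),\qquad\min(1,R_k^j(s_k))\quad(1\le j\le J).
$$
Let $\mathcal N_k(M)$ be the set of $r\in(0,1)$ that lie outside $[\ell/M,M\ell]$ for every critical scale $\ell$.

**Lemma 7.1.** *Suppose, along a subsequence, that $M_k\to\infty$, $r_k\in\mathcal N_k(M_k)$ and $r_k>\varepsilon_k$. Evaluate $H_k,A_k,e_k,e_k'$ at $(x_k,r_k)$, and put $\alpha_k^2=e_k+r_k$. Then $|H_k|+A_k=O(\alpha_k^2)$. If $e_k'=o(\alpha_k^2)$, then*
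$$H_k-\kappa A_k=o(\alpha_k^2).$$

*Proof.* Work in the frame $(s_k,r_k)$, passing to subsequences as needed. We have $r_k\to0$ and $\varepsilon_k':=\varepsilon_k/r_k\to0$.

Each ratio $R_k^j(s_k)/r_k$ tends to $0$ or $\infty$. So the frame is separated from the maximal family. Hence $u_k$ tends to a constant $p$, and $\alpha_k\to0$.

The ratio $|d_k(x_k)|/r_k$ also tends to $0$ or $\infty$. So each of the half-lines $\{s>0\}$ and $\{s<0\}$ is either *free*, meaning that it lies in the limit domain, or *exterior*.

Let $V_k=(U_k-U_k(0,1))/\alpha_k$, so that $\|V_k\|\le1$. Locally $|\nabla(u_k-U_k)|\le Cr_k=o(\alpha_k)$.

For fixed $\sigma\ne0$ and large $k$ we have $R_k(s_k+\sigma r_k)\ge|\sigma|r_k/2$. By Lemma 5.3 and (2.7), the smallness hypothesis of Lemma 3.1 holds near the boundary point $y=0$, $s=\sigma$. Apply that lemma on a free half-line, and odd reflection on an exterior one. Near this point we obtain
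$$
|\nabla V_k|\le C_\sigma t^{-1/4},\qquad|\nabla W(v_k)|\le C_\sigma\varepsilon_k'\alpha_k. \tag{7.1}
$$
Together with interior estimates and $|H|\le Ce$, this proves the first assertion. It also shows that $v_k\to p$ uniformly near these points. By (2.5) we have $p\in N$, and then $\delta(v_k)=o(\alpha_k)$ there by (2.1).

Now assume $e_k'=o(\alpha_k^2)$. Then $V_k$ converges to a harmonic function $V(z)$, uniformly near each boundary point $\sigma\neq0$. Integrating the weight in $y$ gives
$$
\int_{\mathbb R^2_+}t^{1/2}(1+|z|)^{-1}|\nabla V|^2\,dz<\infty. \tag{7.2}
$$
The limit satisfies the following boundary conditions.

- On the union of the exterior half-lines, $V$ is a single constant, because $U_k=0$ there.
- On a free half-line, $\partial_\nu\Pi_pV=0$. This follows from (7.1) and the bound $|\Pi_p\nabla W(a)|\le C|a-p|\,|\nabla W(a)|$.
- The function $(I-\Pi_p)V$ is a single constant on $\mathbb R\setminus\{0\}$. Indeed, the values of $v_k$ at two fixed nonzero points tend to $p$, differ by $O(\alpha_k)$, and lie within $o(\alpha_k)$ of $N$.

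Choose an orthonormal basis adapted to $T_pN$, and let $\varphi$ be a component of $V$. On each half-line either $\varphi_s=0$ or $\varphi_t=0$. So $(\partial_z\varphi)^2$ extends by reflection to a holomorphic function on $\mathbb C\setminus\{0\}$. Subharmonicity of $|\partial_z\varphi|$, Cauchy–Schwarz and (7.2) give
$$|z|\,|\nabla\varphi|\le C\big(|z|^{-1/4}+|z|^{1/4}\big).$$
Thus $z^2(\partial_z\varphi)^2$ is constant, and $\varphi=c_0+c_1\log|z|+c_2\arg z$. Either $\varphi$ satisfies a Neumann condition on some half-line, or $\varphi(1)=\varphi(-1)$. In both cases $c_2=0$. We conclude that
$$V=\mathbf a\log|z|+\text{const}\qquad\text{for some }\mathbf a\in\mathbb R^m.$$

By (7.1) and dominated convergence, $A_k/\alpha_k^2\to\pi|\mathbf a|^2$. By (6.2), $H_k/\alpha_k^2\to\int_0^\infty I_V\,dt$. Since
$$|V_t|^2-|V_s|^2=-|\mathbf a|^2\,\partial_t\frac t{s^2+t^2},$$
this integral equals
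$$\lim_{t\to0}|\mathbf a|^2\int K(y,s)\frac t{s^2+t^2}\,dy\,ds=\kappa\pi|\mathbf a|^2 .\qquad∎$$

**Proposition 7.2.** *If $G_k(x_k)$ is bounded and $G_k'(x_k)\to0$, then*
$$
\lim_{M\to\infty}\limsup_k\Big|F_k(x_k)-\kappa\int_{\mathcal N_k(M)}A_k(x_k,r)\frac{dr}r\Big|=0 .
$$
*In particular, $\liminf_kF_k(x_k)\ge0$.*

*Proof.* We split the scales into three classes.

*Scales near a critical scale.* For fixed $M$, the set $(0,1)\setminus\mathcal N_k(M)$ has bounded $dr/r$ measure. By (6.4), its contribution to $F_k(x_k)$ tends to zero.

*Scales $r\le\varepsilon_k/M$.* Integrate (3.2) at scale $\varepsilon_k$, and use $|\nabla U_k|\le C/t$ for $t\ge c\varepsilon_k$. This gives
$$
|H_k(x_k,r)|\le C(r/\varepsilon_k)^{1/2},\qquad\int_0^rA_k(x_k,r')\frac{dr'}{r'}\le Cr/\varepsilon_k .
$$
These scales contribute $O(M^{-1/2})$.

*The remaining scales.* For every $\tau>0$ there is $M_\tau$ such that
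$$
|H_k-\kappa A_k|\le\tau(e_k+r)+M_\tau e_k'\qquad\text{for }k\ge M_\tau,\ r\in\mathcal N_k(M_\tau),\ r>\varepsilon_k .
$$
Otherwise, take a sequence of violations with $M_\tau\to\infty$. The first assertion of Lemma 7.1 forces $e_k'=o(\alpha_k^2)$, and the second then gives a contradiction.

For $M\ge M_\tau$, these scales therefore contribute at most $\tau(G_k(x_k)+1)+M_\tau G_k'(x_k)$. Let $k\to\infty$, then $M\to\infty$, then $\tau\to0$. ∎

## 8. Proof of Theorem 1(iii) and Corollary 2

**Step 1: $\int\chi^2|F_k|\,\mathfrak m_k\,dx\to0$.** We claim that, for every $\tau>0$, the set $\{x\in D_2:F_k(x)<-\tau\}$ has $\mathfrak m_k\,dx$ measure tending to zero.

If not, Lemmas 5.1 and 6.2 and Chebyshev's inequality provide, along a subsequence, points $x_k=(y_k,s_k)$ in this set with
$$y_k\in\mathcal G_k,\qquad G_k(x_k)\le C,\qquad G_k'(x_k)\to0.$$
After extracting a maximal family on these slices, this contradicts Proposition 7.2.

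Since $|F_k|\le CG_k$, the claim and the $L^2$ bound of Lemma 6.2 give $\int\chi^2F_k^-\,\mathfrak m_k\,dx\to0$. Now (6.5) completes the step.

**Step 2: choice of a slice and of centres.** By Step 1, Lemma 6.2 and Fubini's theorem, we can choose $y_k\in\mathcal G_k$ with $|y_k|<1$ such that
$$
\int_{-1}^1\big[(|F_k|+G_k')\,\mathfrak m_k\big](y_k,s)\,ds\to0,\qquad\int_{-1}^1\big[G_k\mathfrak m_k\big](y_k,s)\,ds\le C.
$$
Extract a maximal family on these slices. Each $b_j$ is nonconstant and harmonic, with $|\partial_sb_j|=|\partial_tb_j|$. Hence
$$\liminf_k\int_{|s-s_k^j|<r_k^j}\mathfrak m_k(y_k,s)\,ds>0.$$
We may therefore move each $s_k^j$ by at most $r_k^j$ so that, at $x_k^j=(y_k,s_k^j)$, both $F_k$ and $G_k'$ tend to zero and $G_k$ stays bounded. Along a subsequence this only translates the bubbles, and the family remains maximal.

Let $\mathcal N_k^j(M)$ be the set of scales associated with $x_k^j$. Proposition 7.2 gives
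$$
\lim_{M\to\infty}\limsup_k\int_{\mathcal N_k^j(M)}A_k(x_k^j,r)\frac{dr}r=0\qquad(1\le j\le J). \tag{8.1}
$$

**Step 3: summing the energy.** Let $\Omega_k(R)$ be the union of the hyperbolic discs of radius $R$ about the points $s_k^j+ir_k^j$. For large $k$ these discs are disjoint and lie in $\{|z|<1/2\}$. By smooth convergence,
$$\lim_{R\to\infty}\lim_k\int_{\Omega_k(R)}|\nabla U_k|^2(y_k,z)\,dz=\sum_jE(b_j).$$
In view of (5.2), it remains to show that the slice energy in $\{|z|<1/2\}\setminus\Omega_k(R)$ tends to zero as $k\to\infty$ and then $R\to\infty$.

Cover the half-disc $\{|z|<1/2\}$ by the sets $\mathcal C_k^j$ on which $R_k^j=\min_iR_k^i$. Fix $j$ and $M$. The part of $\mathcal C_k^j$ where $|z-s_k^j|\in\mathcal N_k^j(M)$ is controlled by (8.1). The rest is covered by the finitely many sets
$$
\mathcal C_k^j\cap\{\ell_k/M\le|z-s_k^j|\le M\ell_k\},
$$
where $\ell_k$ is a critical scale of $x_k^j$.

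On such a set $R_k\ge\ell_k/M$. By (5.4), the slice energy density is equi-integrable there in the frame $(s_k^j,\ell_k)$. Along a subsequence it therefore differs from $|\nabla b|^2$ by $o(1)$ in $L^1$ of this set, where $b$ is the limit in that frame. There are two cases.

- The frame is separated from the maximal family. Then $b$ is constant and the contribution vanishes.
- The frame stays at bounded hyperbolic distance from a member of the family. Then $\Omega_k(R)$ exhausts the half-plane in this frame as $R\to\infty$, so the contribution outside $\Omega_k(R)$ again vanishes.

Letting $k\to\infty$, then $R\to\infty$, then $M\to\infty$, we obtain $\theta=\sum_jE(b_j)$. ∎

**Proof of Corollary 2.** By [MS, Corollary 3.6], $|v_k|\le1$, so Theorem 1 applies with $N=\mathbb S^{m-1}$.

Compose a bubble with a conformal map from the disc to the half-plane. The result is smooth on the closed disc [Sch]. It is a branched minimal disc in the unit ball that meets the sphere orthogonally. By the theorem of Fraser and Schoen [FS], every such disc, in any codimension, has a flat equatorial disc as its image.

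The bubble is therefore the extension of a finite-energy half-harmonic map into a great circle. By [MS, Theorem 4.25], it is a finite Blaschke product or the conjugate of one, and $E(b)\in\{2\pi,4\pi,\dots\}$. Theorem 1(iii) now gives $\theta=2\pi q$ almost everywhere.

Finally, the defect measure of [MS] is the defect of $|\nabla v_k^e|^2$ on $\omega$ [MS, Section 7]. By Theorem 1(ii), it equals $2\pi q\,\mathcal H^{n-1}\llcorner(\Sigma\cap\omega)$. ∎
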